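# Kac–Rice approach to the Ginibre–Poisson transition in non-Hermitian random matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend Fyodorov's Kac–Rice formula from one eigenpair to all correlation functions of a normal matrix perturbed by a complex Ginibre matrix, and analyse the result in two cases. (i) For an arbitrary normal matrix and noise of arbitrary strength, the local statistics are those of the Ginibre ensemble as soon as one explicit parameter diverges. (ii) For the non-Hermitian Rosenzweig–Porter model we find the complete phase diagram. The local statistics change from Ginibre to Poisson when the disorder variance crosses a window of bounded width around an explicit multiple of $\log N$. Inside the window they converge to a universal process which is neither. We also determine the inverse participation ratios of individual eigenvectors in all three regimes. This proves Fyodorov's conjecture of a non-ergodic extended phase and answers his question about its local statistics.

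## 1 Introduction

Let $G$ be an $N\times N$ matrix with independent standard complex Gaussian entries, $\mathbb E|G_{ij}|^2=1$. We study
$$X=A+\sqrt t\,G,\qquad t>0,$$
with $A$ normal. By unitary invariance we may take $A=\operatorname{diag}(a_1,\dots,a_N)$, and we call the $a_i$ *sites*. The eigenvalues of $X$ are denoted by $\lambda_j$ and their $k$-point correlation function by $\rho_k$. The inverse participation ratios of a unit right eigenvector ${\bf v}$ are $I_q=\sum_i|v_i|^{2q}$.

The *Ginibre process* is the determinantal process with kernel $\pi^{-1}e^{z\bar w-(|z|^2+|w|^2)/2}$. Scalars stand for multiples of the identity, and $\|\cdot\|$ is the Hilbert–Schmidt norm.

Fyodorov [1, Theorem 1.1] proved that, for a matrix with simple spectrum, the phase-averaged empirical measure of the eigenpairs $(z,{\bf v})$ has density
$$\frac1\pi\,\delta^{(2N)}\big((X-z){\bf v}\big)\,\delta({\bf v}^*{\bf v}-1)\,\Big|\frac{d}{dz}\det(X-z)\Big|^2. \tag{1.1}$$
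He used it to compute one-point quantities. Our starting point is a version for $k$ eigenvalues, in which the dimension of the integral does not depend on $N$.

Let $T,Q,S$ range over the strictly upper triangular, the complex and the Hermitian $k\times k$ matrices, with Lebesgue measure in the independent entries. Put $Z=\operatorname{diag}(z_1,\dots,z_k)$, $Y=Z+T$ and $P=P_0+iS$. Here $P_0$ is any positive definite matrix, and it may depend on $T$. Define
$$M_i=\begin{pmatrix}a_i-Z&Q\\-Q^*&(a_i-Z)^*\end{pmatrix},\qquad B_i=P+(a_i-Y)(a_i-Y)^*,\qquad \Sigma=\sum_iM_i^{-1}\otimes\xi_i\xi_i^* .$$
Brackets $\langle\cdot\rangle$ denote the normalized Gaussian integral over $\xi_i\in\mathbb C^k$ with the complex weight $\prod_ie^{-\xi_i^*B_i\xi_i}$.

**Theorem 1.1 ($k$-point Kac–Rice formula).** *For $N>k^2$, with $\Delta=\prod_{j<l}(z_j-z_l)$,*
$$\rho_k(z_1,\dots,z_k)=\frac{|\Delta|^2}{(2\pi)^k\pi^{2k^2}}\int dT\,dQ\int dS\;e^{\operatorname{Tr}(P-QQ^*)/t}\,\langle\det\Sigma\rangle\prod_{i=1}^N\frac{\det M_i}{\det B_i}. \tag{1.2}$$
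*For $k=1$, the intensity weighted by a power of $I_q$ or by $e^{-y|v_1|^2}$, $y>0$, is obtained by inserting that weight in the brackets, with $|v_i|^2=t|\xi_i|^2$.*

### 1.1 An overview of previous works

Ginibre bulk statistics for $A+\sqrt tG$ are known under regularity assumptions on $A$. Maltsev and Osman [2] assume resolvent estimates of local-law type. Zhang [3] treats normal $A$ with a bounded number of distinct eigenvalues. Afanasiev, Shcherbina and Shcherbina [4] treat the two-point function for rather general $A$, not necessarily normal.

De Tomasi and Khaymovich [5] introduced the non-Hermitian Rosenzweig–Porter (NHRP) model and argued that it has no fractal phase on polynomial scales. Fyodorov [1] found its one-point statistics at fixed disorder strength. He conjectured that a non-ergodic extended phase appears when the disorder variance is of order $\log N$. He left open both the behaviour of typical eigenvectors and the local eigenvalue statistics.

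Cipolloni, Erdős and Henheik [6] study general Rosenzweig–Porter models, including the non-Hermitian one, through local laws. These allow non-Gaussian noise but carry factors $N^\varepsilon$. For the Hermitian model, Fyodorov, Shcherbina and Shcherbina [7] proved concentration of $I_q$ by the Kac–Rice method.

The algebra behind Theorem 1.1 is known. Iterating (1.1) amounts to the incomplete Schur decomposition [8, 2], and the duality for characteristic polynomials appears in [9, 2]. Han [10] combined these tools to obtain a Ginibre–Poisson crossover for Gaussian band matrices. Compression determinants occur in [2, 7, 10], and [10] also controls eigenvalue counts by Jensen's formula. The contribution here is an asymptotic analysis which is uniform in $A$ and $t$, together with its consequences.

### 1.2 Overview of the paper

Section 2 states the results. Section 3 treats normal deformations and Section 4 the NHRP model. Theorem 1.1 is proved in Appendix A.

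## 2 Discussion of the main results

### 2.1 Case 1: an arbitrary normal deformation

Let $A$, $t$ and $z_0\in\mathbb C$ depend on $N$ in any way. Suppose that $R>0$ solves $t\sum_i(R+|a_i-z_0|^2)^{-1}=1$, and put
$$s_i=\frac{R}{R+|a_i-z_0|^2},\qquad \kappa=\sum_is_i^2,\qquad \beta=\sum_is_i^2\,\frac{a_i-z_0}{\sqrt R},\qquad \gamma=\frac{\kappa^2+|\beta|^2}{\kappa R}.$$

**Theorem 2.1.** *If $\kappa\to\infty$, then all correlation functions of the points $\sqrt\gamma(\lambda_j-z_0)$ converge locally uniformly to those of the Ginibre process.*

*If also $q>0$ and $\sum_is_i^q\to\infty$, then the intensity of these points weighted by $(I_q/\bar I_q-1)^2$ tends to zero locally uniformly, where*
$$\bar I_q=\Gamma(q+1)\sum_is_i^q\Big/\Big(\sum_is_i\Big)^q .$$

**Remark.** Nothing else is assumed about the sites or about $t$, and the condition cannot be weakened in general. For $A=0$ and $t=1/N$ one has $\kappa=N(1-|z_0|^2)^2$. So $\kappa\to\infty$ says exactly that $z_0$ is many eigenvalue spacings inside the edge.

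### 2.2 Case 2: the non-Hermitian Rosenzweig–Porter model

Consider
$$G_{\rm NHRP}=N^{-1/2}G+\sigma\operatorname{diag}(b_1,\dots,b_N),$$
where the $b_i$ are i.i.d., independent of $G$, with a bounded density $\nu$ on $\mathbb C$. Assume that $\nu$ is positive and Hölder continuous near a point $u$, and let $u_N\to u$. We look at the spectrum near $\sigma u_N$.

For fixed $\sigma$ the law of large numbers gives $\kappa\asymp N$, so Theorem 2.1 yields Ginibre statistics. From now on $\sigma=\sigma_N\to\infty$, at any speed. Set
$$\ell^2=\pi\nu(u_N)N,\qquad t=\frac{\pi\nu(u_N)}{\sigma^2},\qquad a_i=\ell\,(b_i-u_N).$$
Then the unfolded matrix $\ell(\sigma^{-1}G_{\rm NHRP}-u_N)$ is $X=A+\sqrt tG$. The phase diagram is governed by
$$\theta_N=\frac1t-\log\ell^2-c_\nu(u),\qquad c_\nu(u)=\frac1{\pi\nu(u)}\int\frac{\nu(b)-\nu(u){\bf 1}_{|b-u|<1}}{|b-u|^2}\,d^2b .$$

**Theorem 2.2.** *Suppose $\theta_N\to\theta\in[-\infty,+\infty]$. The eigenvalues of $X$ converge in law to a point process $\Xi_\theta$ which depends only on $\theta$, and does so continuously. Moreover, fix $q>1$. The following statements on eigenvectors hold in probability, simultaneously for all eigenvalues of $X$ in any fixed disc.*

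*(i) If $\theta=-\infty$, then $\Xi_\theta$ is the Ginibre process and*
$$I_q\sim\frac{\Gamma(q+1)}{q-1}\,t^q\,e^{(q-1)\theta_N}. \tag{2.1}$$

*(ii) If $\theta$ is finite, then $\Xi_\theta$ is neither the Ginibre process nor a homogeneous Poisson process, and $t^{-q}I_q$ is tight in $(0,\infty)$.*

*(iii) If $\theta=+\infty$, then $\Xi_\theta$ is the Poisson process of intensity $1/\pi$. If $a_j$ is the site nearest to the eigenvalue, then $|v_j|^2\sim t\theta_N$ and $\sum_{i\ne j}|v_i|^{2q}=O(t^q)$. In particular $I_q\sim(t\theta_N)^q$.*

By passing to subsequences, the limit is Ginibre **if and only if** $\theta_N\to-\infty$, and Poisson **if and only if** $\theta_N\to+\infty$.

The critical process is explicit. Let $(a_i)$ be a Poisson process of intensity $1/\pi$, and put
$$s_i=(1+|a_i|^2)^{-1},\qquad \chi=\lim_{L\to\infty}\Big(\sum_{|a_i|<L}s_i-\log(1+L^2)\Big).$$
Given $(a_i)$, the correlation functions of $\Xi_\theta$ are given by (1.2) with $P_0=1$ and with the integrand
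$$e^{(\theta-\chi)\operatorname{Tr}(P-QQ^*)}\,\langle\det\Sigma\rangle\prod_{i=1}^\infty\Big(\frac{\det M_i}{\det B_i}\,e^{s_i\operatorname{Tr}(P-QQ^*)}\Big). \tag{2.2}$$

We now turn to the scaling conjectured in [1, Section 2.3.1].

**Corollary 2.3.** *Let $\nu(b)=(2\pi)^{-1}e^{-|b|^2/2}$, $\sigma^2=\frac\mu2\log N$ and $q>1$. For a spectral point $w$ of $G_{\rm NHRP}$ put $\mu_{\rm eff}=\mu e^{|w|^2/2\sigma^2}$.*

*(a) Fix $u=w/\sigma$ with $\mu_{\rm eff}<1$. The normalized mean density at $w$ is asymptotic to $\nu(u)/\sigma^2$. The annealed conditional mean $\mathbb E[I_q\mid w]$ is asymptotic to the right side of (2.1), which is of order $(\log N)^{-q}N^{-(q-1)(1-\mu_{\rm eff})}$.*

*(b) For every $\varepsilon>0$, all but an expected $o(N)$ eigenpairs satisfy*
$$\Big|\frac{\log I_q}{\log N}+(q-1)(1-\mu_{\rm eff})\Big|<\varepsilon\ \text{ if }\mu_{\rm eff}<1,\qquad \Big|I_q-\Big(1-\frac1{\mu_{\rm eff}}\Big)^q\Big|<\varepsilon\ \text{ if }\mu_{\rm eff}>1 .$$
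*The expected fraction of eigenvalues with $\mu_{\rm eff}<1$ tends to $\max(1-\mu,0)$.*

Here $\mathbb E[I_q\mid w]$ is the ratio of the weighted to the unweighted mean density, as in [1]. Part (a) is the conjectured asymptotics throughout the extended phase, and (b) shows that it also describes typical eigenvectors.

Beyond the mobility edge $\mu_{\rm eff}=1$, localization is only partial. One site carries the fraction $1-1/\mu_{\rm eff}$ of the squared norm, and every other site carries $O(1/\log N)$. Full localization on one site requires $\sigma^2\gg\log N$.

### 2.3 Discussion of the method and open problems

Since $X^T$ has the law of $X$, the results also hold for left eigenvectors. The proofs use that the noise is Gaussian and that $A$ is normal, and we do not remove either assumption. At $\mu_{\rm eff}=1$ we obtain the predicted order $(\log N)^{-q}$ of $I_q$ in probability, but not its annealed mean. We also do not prove that distinct finite values of $\theta$ give distinct processes.

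## 3 Proofs for normal deformations

Replacing $X$ by $(X-z_0)/\sqrt R$, we take $z_0=0$ and $R=1$. Thus $s_i=(1+|a_i|^2)^{-1}$, and $\kappa,\beta,\gamma$ are as in Section 2.1. Put
$$\vartheta=\frac1t-\sum_is_i,\qquad \Lambda=(\kappa^2+|\beta|^2)^{1/2},\qquad\text{so that}\quad\gamma=\Lambda^2/\kappa .$$
Fix $k$ and $L\ge1$. We prove bounds in two settings at once.

* **(E)** $\vartheta=0$, $\kappa\to\infty$ and $|z_j|\le L\gamma^{-1/2}$.
* **(C)** $\vartheta$, $\sum s_i^{3/2}$ and $1/\kappa$ are bounded, and $|z_j|\le L$.

In both, for large $N$,
$$|z_j|\le L,\qquad \kappa\ge c,\qquad |\vartheta|+|\beta|\,\|Z\|+\kappa\|Z\|^2\le C\sqrt\kappa . \tag{3.1}$$
Constants do not depend on $N$, $i$ or the integration variables. We write "poly" for a bound $C(1+\|S\|+\|T\|+\|Q\|)^C$. A site is *near* if $|a_i|\le2L$ and *far* otherwise. There are at most $C\kappa$ near sites.

### 3.1 Bounds on the integrand

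Take $P_0=1+\Pi$ with $\|\Pi\|\le\frac12$, and write
$$D_i=a_i-Z,\quad n_i=\det(1+D_iD_i^*),\quad B_i^0=1+(a_i-Y)(a_i-Y)^*,$$
$$\tau=1+\|T\|,\quad \omega=\|S\|^2+\|T\|^2 .$$
The triangle inequality gives $c\tau^{-2}\le s_iB_i^0\le C\tau^2$, and hence $\|B_i^{-1}\|\le C\tau^2s_i$.

Write $B_i^0=s_i^{-1}-\Gamma_i$ with $\Gamma_i=\bar a_iY+a_iY^*-YY^*$. The identity $(B_i^0)^{-1}=s_i+s_i^2\Gamma_i+s_i^2\Gamma_i(B_i^0)^{-1}\Gamma_i$ gives
$$\sum_i(B_i^0)^{-1}=\frac1t-\vartheta+\bar\beta Y+\beta Y^*+O(\kappa\tau^4\|Y\|^2). \tag{3.2}$$

**Lemma 3.1.** *For every site,*
$$|\det B_i|\ge n_i\,\frac{\det(B_i^0+\Pi)}{\det B_i^0}\,\Big(1+cs_i^2\min(\omega,\omega^{1/(4k)})\Big)^{1/2}.$$

*Proof.* We drop the index $i$. By the Cauchy–Binet formula, $\det B^0$ is the sum of the squared moduli of all minors of $a-Y$. The principal minors contribute $n$. At a near site $n\le C$, and the off-diagonal entries contribute $\|T\|^2$.

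At a far site, the non-principal minors of order $k-1$ contribute $|\det D|^2\|E\|^2\ge cn\|E\|^2$, where $E=(a-Y)^{-1}-D^{-1}$ is strictly upper triangular. We have $-T=D\sum_{m=1}^{k-1}(-ED)^m$ and $\|D\|\le Cs^{-1/2}$. Hence $\|T\|\le C\max(y,y^k)$ with $y=\|E\|/s$. In both cases
$$\det B^0\ge n\big(1+cs^2\min(\|T\|^2,\|T\|^{2/k})\big).$$

Next put $\tilde S=(B^0+\Pi)^{-1/2}S(B^0+\Pi)^{-1/2}$. Then
$$\frac{|\det B|^2}{\det(B^0+\Pi)^2}=\det(1+\tilde S^2)\ge1+cs^2\tau^{-4}\|S\|^2 .$$
Finally,
$$\min(\|T\|^2,\|T\|^{2/k})+\tau^{-4}\|S\|^2\ge c\min(\omega,\omega^{1/(4k)}).$$
This is clear for $\omega\le1$. For $\omega>1$ the first term suffices if $\|T\|^2\ge\frac12\omega^{1/4}$, and the second suffices otherwise. ∎

**Lemma 3.2.** *Put $h=\|QQ^*-1\|$ and $\psi(x)=\min(x^2,x)$. Then*
$$e^{(k-\operatorname{Tr}QQ^*)/t}\,\Big|\langle\det\Sigma\rangle\prod_i\frac{\det M_i}{n_i}\Big|\le{\rm poly}\cdot\Lambda^{2k^2}\exp\Big\{C\sqrt\kappa\,h-c\sum_i\psi(s_ih)\Big\}.$$

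*Proof.* Split $\Sigma=\Sigma_{\rm near}+\Sigma_{\rm far}$ and expand the determinant in products of complementary minors. The brackets factorize over the two groups of sites.

*Far sites.* At $Z=0$ one has $M_iM_i^*\ge|a_i|^2$, so in general $\|M_i^{-1}\|\le Cs_i^{1/2}$. The resolvent identity gives
$$M_i^{-1}=s_i\operatorname{diag}(\bar a_i,a_i)+O(s_i\,{\rm poly}),\qquad B_i^{-1}=s_i+O(s_i^{3/2}\,{\rm poly}).$$
Thus $\langle\Sigma_{\rm far}\rangle=\operatorname{diag}(\bar\beta,\beta)\otimes1+O(\kappa\,{\rm poly})$. Joint cumulants of $m\ge2$ entries add over sites, so they are at most ${\rm poly}\cdot\sum s_i^{3m/2}\le{\rm poly}\cdot\kappa$. A minor of order $m$ therefore has bracket at most ${\rm poly}\cdot\Lambda^m$.

*Near sites.* Let $\varsigma_{ij}$ be the singular values of $M_i$. Insert the singular value decompositions and apply the Cauchy–Binet formula to a minor of $\Sigma_{\rm near}$ of order $m$. It becomes a sum, over sets $I$ of $m$ pairs $(i,j)$, of $\prod_I\varsigma_{ij}^{-1}$ times a polynomial in the $\xi_i,\bar\xi_i$. That polynomial has a bounded number of terms, with bounded degrees and coefficients. By Wick's rule, the bracket of the minor times $\prod_{\rm near}\det M_i$ has modulus at most
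$${\rm poly}\sum_{|I|=m}\prod_{(i,j)\notin I}\varsigma_{ij}\le{\rm poly}\cdot\kappa^m\prod_{i\ {\rm near}}\prod_j(\varsigma_{ij}+\kappa^{-1}).$$

*The product.* Put $\epsilon_i=C(1+h)/\kappa$ at near sites and $\epsilon_i=0$ at far sites, so that $\sum\epsilon_i\le C(1+h)$. The two estimates, followed by Fischer's inequality, give
$$\Big|\langle\det\Sigma\rangle\prod_i\det M_i\Big|\le{\rm poly}\cdot\Lambda^{2k^2}\prod_i\det(M_iM_i^*+\epsilon_i)^{1/2}$$
$$\le{\rm poly}\cdot\Lambda^{2k^2}\prod_{K\in\{QQ^*,\,Q^*Q\}}\ \prod_i\det(D_iD_i^*+K+\epsilon_i)^{1/2}.$$
Let $W_i=(1+D_iD_i^*)^{-1}\asymp s_i$ and $\Omega_i=W_i^{1/2}(K-1+\epsilon_i)W_i^{1/2}$. Since $\log(1+x)\le x-c\psi(|x|)$ and $\psi$ is Lipschitz,
$$\log\frac{\det(D_iD_i^*+K+\epsilon_i)}{n_i}=\log\det(1+\Omega_i)\le\operatorname{Tr}W_i(K-1)-c\psi(s_ih)+C\epsilon_i .$$
By (3.2) at $T=0$ and (3.1), $\sum_iW_i=1/t+O(\sqrt\kappa)$. Summing over $i$ proves the lemma. ∎

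### 3.2 Proof of Theorem 2.1

We are in setting (E). Rescale by
$$\hat Y=\hat Z+\hat T=\sqrt\gamma\,Y,\qquad \hat S=\sqrt\kappa\,S,\qquad Q=(1+\kappa^{-1/2}H)^{1/2}U,$$
with $H$ Hermitian and $U$ unitary. Then $dQ$ is a constant times $\kappa^{-k^2/2}dH\,dU$. In $\gamma^{-k}\rho_k$, these Jacobians and $|\Delta|^2$ produce the factor $(\gamma\kappa)^{-k^2}=\Lambda^{-2k^2}$.

It suffices to treat subsequences along which $\hat Z$ converges, $\kappa/\Lambda\to\alpha$ and $\beta/\Lambda\to\hat\beta$. Note that $\alpha^2+|\hat\beta|^2=1$.

*Domination.* When $|\beta|\gg\kappa$, the decay in $T$ comes from oscillation in $S$. To capture it we choose
$$\Pi=\frac{\bar\beta T+\beta T^*}{\sqrt\kappa\,\Lambda\,\tau^6\|T\|}\quad(\Pi=0\text{ if }T=0),\qquad\text{and put}\quad x=\frac{|\beta|^2\|T\|}{\sqrt\kappa\,\Lambda}.$$
Then $\|\Pi\|\le2\kappa^{-1/2}\tau^{-6}$. Expanding the logarithm to second order and using (3.2), we get
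$$\log\Big(e^{\operatorname{Tr}\Pi/t}\prod_i\frac{\det B_i^0}{\det(B_i^0+\Pi)}\Big)\le-\frac{2x}{\tau^6}+C\sqrt\kappa\,\frac{\|T\|^2}{\tau^2}+C .$$
Since $1+s^2y\ge(1+y)^{s^2}$ for $y\ge0$, the last factors in Lemma 3.1 have product at least $(1+\omega)^{c\kappa}$. This absorbs the middle term above. Hence, for every $m$ and all large $N$,
$$\Big|e^{(\operatorname{Tr}P-k)/t}\prod_i\frac{n_i}{\det B_i}\Big|\le C(1+\omega)^{-c\kappa}e^{-2x/\tau^6}\le\frac{C_m}{(1+\|\hat S\|)^m(1+\|\hat T\|)^m}.$$
For the last step we used three bounds:
$$e^{-2x/\tau^6}\le C_m\tau^{6m}(1+x)^{-m},\qquad (1+\omega)^{-c\kappa}\le C_m\tau^{-6m}(1+\kappa\omega)^{-m},\qquad \|\hat T\|\le\sqrt\kappa\|T\|+x .$$

Also $\sum\psi(s_ih)\ge\kappa\psi(h)=\min(\|H\|^2,\sqrt\kappa\|H\|)$. So the exponent in Lemma 3.2 is at most $C-\|H\|$ for large $N$. The rescaled integrand thus has an integrable majorant.

*Pointwise limit.* For $k\times k$ matrices $E,Y_1,Y_2$ of norm at most a small $\delta$, we have, uniformly in $a$ and with $s=(1+|a|^2)^{-1}$,
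$$\log\det\big(1+E+(a-Y_1)(\bar a-Y_2)\big)=f_a+s\operatorname{Tr}E+s^2\operatorname{Tr}\big[Y_1Y_2-\tfrac12E^2+E(\bar aY_1+aY_2)\big]+O(s^2\delta^3). \tag{3.3}$$
Here $f_a$ depends only on $a$ and the spectra of $Y_1$ and $Y_2$.

To see this, expand $\operatorname{Tr}\log\big(1+s(E-\bar aY_1-aY_2+Y_1Y_2)\big)$. Orders four and higher are $O(s^2\delta^4)$. The traces of powers of $Y_1$ alone or $Y_2$ alone go into $f_a$. The only remaining cubic term which is not evidently $O(s^2\delta^3)$ is $\operatorname{Tr}(\bar aY_1^2Y_2+aY_1Y_2^2)$, and its total coefficient is $s^2-s^3|a|^2=s^3$.

Conjugating $M_i$ by $\operatorname{diag}(1,Q^*)$ shows that
$$\det M_i=\det\big(QQ^*+(a_i-Z)(\bar a_i-Q^{*-1}Z^*Q^*)\big).$$
So (3.3) applies to both $M_i$ and $B_i$, with $\delta=O(\kappa^{-1/2})$ and the same $f_{a_i}$. The terms $s_i\operatorname{Tr}E$ cancel the exponential in (1.2), because $\vartheta=0$. The logarithm of that exponential times the product therefore converges to
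$$\operatorname{Tr}\Big[\alpha^2(\hat Z\hat Z'-\hat Y\hat Y^*)-\tfrac12H^2+H(\bar{\hat\beta}\hat Z+\hat\beta\hat Z')+\tfrac12\hat P^2-\hat P(\bar{\hat\beta}\hat Y+\hat\beta\hat Y^*)\Big], \tag{3.4}$$
where $\hat Z'=U\hat Z^*U^*$ and $\hat P=i\hat S+\lim\sqrt\kappa\,\Pi$.

At all sites we now have
$$M_i^{-1}=s_i\begin{pmatrix}\bar a_i&-U\\U^*&a_i\end{pmatrix}+O(s_i\delta),\qquad B_i^{-1}=s_i+O(s_i^{3/2}\delta).$$
It follows that
$$\langle\Sigma\rangle=\begin{pmatrix}\bar\beta&-\kappa U\\\kappa U^*&\beta\end{pmatrix}\otimes1+o(\kappa).$$
The higher cumulants are $O(\kappa)$, so $\Lambda^{-2k^2}\langle\det\Sigma\rangle\to1$.

The Gaussian integrals of the exponential of (3.4) over $H$ and $\hat S$ replace $\alpha^2$ by $\alpha^2+|\hat\beta|^2=1$. Hence
$$\gamma^{-k}\rho_k\longrightarrow c_k|\Delta(\hat Z)|^2\int d\hat T\,dU\,e^{\operatorname{Tr}(\hat ZU\hat Z^*U^*-\hat Y\hat Y^*)},$$
where $c_k$ depends only on $k$. This limit is the same for all admissible sequences. One such sequence is $A=0$, $t=1/N$, for which the limit is the Ginibre correlation function.

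*Eigenvectors.* Take $k=1$, and put $\mathcal J=\sum|\xi_i|^{2q}=t^{-q}I_q$ and $m_q=\sum s_i^q$. We have $\langle|\xi_i|^{2p}\rangle=\Gamma(p+1)B_i^{-p}=O(s_i^p)$ for $p>0$.

The near part of $\mathcal J$ has $O(m_q)$ terms. Every joint cumulant of the far part of $\mathcal J$ with itself and with entries of $\Sigma_{\rm far}$ is at most ${\rm poly}\cdot m_q$. So, whenever $m_q\ge c$,
$$\text{Lemma 3.2 holds for }\langle\mathcal J^l\det\Sigma\rangle,\ l=1,2,\text{ with an extra factor }m_q^l. \tag{3.5}$$

At fixed rescaled variables, $\langle\mathcal J\rangle\sim\Gamma(q+1)m_q$, and all other cumulants involving $\mathcal J$ are $O(m_q)$. If $m_q\to\infty$, the rescaled intensity weighted by $(I_q/\bar I_q)^l$ therefore tends to $1/\pi$ for $l=0,1,2$. Expanding the square finishes the proof. ∎

## 4 Proofs for the non-Hermitian Rosenzweig–Porter model

The sites have mean density $\nu(u_N+a/\ell)/(\pi\nu(u_N))$. It is bounded, and it tends to $1/\pi$ uniformly on $|a|=o(\sqrt N)$. Let $m_N(R)=\mathbb E\sum_i(R+|a_i|^2)^{-1}$. Hölder continuity gives $m_N(R)=\log(\ell^2/R)+c_\nu(u)+o(1)$ when $R=o(N)$, that is,
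$$\frac1t-m_N(R)=\theta_N+\log R+o(1). \tag{4.1}$$

### 4.1 The extended phase

Let $\theta=-\infty$ and $R_N=e^{-\theta_N}$. Then $R_N\to\infty$, and $R_N=o(N)$ because $t\to0$. Put $\bar s_i=R_N/(R_N+|a_i|^2)$. Dominated convergence gives
$$\mathbb E\sum\bar s_i^{\,p}\sim\frac{R_N}{p-1}\quad(p>1),\qquad \mathbb E\sum\bar s_i^{\,2}a_i/\sqrt{R_N}=o(R_N).$$
Consider the last sum and the sums $\sum\bar s_i^{\,p}$ for $p=1,\frac32,2,q$. They have bounded terms and variance $O(R_N)$. By Bernstein's inequality they all lie within $R_N^{3/4}$ of their means, on an event $\mathcal G_N$ of probability at least $1-Ce^{-c\sqrt{R_N}}$.

On $\mathcal G_N$, the function $\sum(R+|a_i|^2)^{-1}$ equals $1/t+o(1)$ at $R=R_N$, by (4.1). Its derivative in $\log R$ is $\asymp-1$ on $[R_N/2,2R_N]$. So the solution $R$ of Section 2.1 satisfies $R\sim R_N$. Consequently
$$\kappa\sim R_N,\qquad \beta=o(R_N),\qquad \gamma\to1,\qquad \sum s_i^q\sim\frac{R_N}{q-1},\qquad \sum s_i=\frac Rt .$$
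Theorem 2.1 holds along every sequence of configurations in $\mathcal G_N$, hence uniformly on $\mathcal G_N$. This proves Theorem 2.2(i).

### 4.2 Three estimates for one eigenvalue

Fix the sites, and write $d_i=a_i-z$ and $d_i'=a_i-z'$. Let $J(z,z')$ be the intensity of eigenvalues at $z$, weighted by $\prod|\lambda_l-z'|^2/|\lambda_l-z|^2$, where the product runs over the other eigenvalues. In (A.1) with $k=1$, this weight replaces $z$ by $z'$ in the determinant. With $x_i=|v_i|^2/t$ and $r=|Q|^2$, Eq. (A.2) gives
$$J(z,z')=\frac1\pi\int_0^\infty dr\,e^{-r/t}\prod_i(r+|d_i'|^2)\int_{\mathbb R_+^N}dx\,e^{-\sum|d_i|^2x_i}\,\delta\Big(\sum x_i-\frac1t\Big)\Big\|\sum_ix_i{\bf w}_i\Big\|^2. \tag{4.2}$$
Here ${\bf w}_i=(\sqrt r,d_i')/(r+|d_i'|^2)\in\mathbb C^2$ has norm $(r+|d'_i|^2)^{-1/2}$. For $z'=z$ we have $J=\rho_1$, and the integrand in $x$ is the eigenpair intensity found in [1].

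*Jensen's bound.* Let $\mathbb D$ be a disc and $\mathcal F$ a set of sites at distance more than $\varrho$ from it. Put $\tilde J=J\prod_{i\in\mathcal F}|d_i/d_i'|^2$. Apply Jensen's formula about $\lambda_j$ to the function $\prod_{l\ne j}(\lambda_l-z')/\prod_{\mathcal F}(a_i-z')$, and then use convexity of the exponential. This gives
$$\mathbb E\sum_{\lambda_j\in\mathbb D}\prod_{l\ne j}\max\Big(1,\frac{\varrho^2}{|\lambda_l-\lambda_j|^2}\Big)\le\int_{\mathbb D}d^2z\int_0^{2\pi}\frac{d\phi}{2\pi}\,\tilde J(z,z+\varrho e^{i\phi}). \tag{4.3}$$
If $\varrho$ is four times the radius of $\mathbb D$, the left side is at least $\mathbb E[n4^{n-1}]$, where $n$ counts the eigenvalues in $\mathbb D$.

*A tilted bound.* For any $p=p(r)>-\min|d_i|^2$,
$$J\le\frac2\pi\int_0^\infty dr\,e^{(p-r)/t}\prod_i\frac{r+|d_i'|^2}{p+|d_i|^2}\cdot(p+|d_1|^2)\Big(\sum_i\frac{(r+|d_i'|^2)^{-1/2}}{p+|d_i|^2}\Big)^2. \tag{4.4}$$
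Indeed, insert $e^{p/t-p\sum x_i}=1$ in (4.2). The $x_i$ become independent exponential variables with rates $p+|d_i|^2$. Bound the norm by the triangle inequality and expand the square. A factor $x_ix_j$ has mean at most twice the product of the two means, and it turns the corresponding laws into Gamma laws. The density of $\sum x_i$ is always at most the rate $p+|d_1|^2$.

*A crude bound.* The shift $N^{-1}\sqrt t\operatorname{Tr}G$ is independent of the traceless part of $G$ and has density at most $N/(\pi t)$. Therefore
$$\rho_1\le N^2/(\pi t). \tag{4.5}$$

### 4.3 The critical window

In this subsection and the next, $s_i=(1+|a_i|^2)^{-1}$. Order the sites by modulus. Those with $|a_i|>L$ contribute $O(L^{2-2p})$ to the mean of $\sum s_i^p$ for $p>1$, and $O(L^{-2})$ to the variance of $\sum s_i$. So the sites, the sums $\sum s_i^p$, and $\sum s_i-m_N(1)$ converge jointly in law. The limits are the Poisson process of intensity $1/\pi$, its corresponding sums, and $\chi$.

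By Skorokhod's theorem we may assume almost sure convergence, and we condition on the sites. The limiting sites are distinct and satisfy $\sum s_i=\infty$. The tails of $\sum s_i^p$ are small uniformly in $N$. By (4.1),
$$\vartheta=\theta_N-\chi+o(1).$$
Now let $\theta$ be finite, so that we are in setting (C).

*Correlation functions.* Take $\Pi=0$ and fix $T,Q,S$. For large $|a_i|$,
$$\det M_i=|\det D_i|^2\big(1+s_i\operatorname{Tr}QQ^*+O(s_i^{3/2})\big),\qquad \det B_i=|\det D_i|^2\big(1+s_i\operatorname{Tr}P+O(s_i^{3/2})\big).$$
For almost every $Q$ all limiting $M_i$ are invertible, and the cumulants of $\Sigma$ are sums of terms $O(s_i^{3/2})$. So the integrand of (1.2) converges to (2.2).

Lemma 3.1, applied to a large fixed number of sites, gives any required polynomial decay in $S$ and $T$. In Lemma 3.2 we have $\sum\psi(s_ih)\ge h\sum_{i\le m}s_i$ once $h\ge1/s_m$. Since $\sum s_i=\infty$, taking $m$ large makes the exponent at most $C-h$. Dominated convergence shows that all $\rho_k$ converge locally uniformly to the functions described by (2.2).

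*Convergence in law.* Use (4.3) with $\mathbb D=\{|z|<L\}$, $\varrho=4L$ and $\mathcal F=\{i:|a_i|>10L\}$. In (4.4) take $p=1+r/2$. The integrand there increases with each quantity $r+|d_i'|^2$, so we may add $1$ to these for $i\notin\mathcal F$. We obtain
$$\tilde J\le C\int_0^\infty dr\,e^{(p-r)/t}\,(p+|a_1|^2)\Big(\sum s_i^{3/2}\Big)^2\prod_iF_r(a_i), \tag{4.6}$$
where
$$F_r(a)=\frac{1+r+|a-z'|^2}{p+|a-z|^2}\quad(|a|\le10L),\qquad F_r(a)=\frac{1+r/|a-z'|^2}{1+p/|a-z|^2}\quad(|a|>10L).$$
In both cases
$$F_r(a)=1+\frac{r-p+O\big(p/(1+|a|)\big)}{p+|a|^2}. \tag{4.7}$$
Hence
$$e^{(p-r)/t}\prod F_r(a_i)\le\exp\Big\{-(r-p)\vartheta(p)+Cp\sum s_i^{3/2}\Big\},\qquad \vartheta(p)=\frac1t-\sum\frac1{p+|a_i|^2}.$$
The function $\vartheta(p)$ is increasing, and it is bounded in $N$ for each $p$. Since $\sum s_i=\infty$, we have $\liminf_N\vartheta(p)\to\infty$ as $p\to\infty$. Thus (4.6) is bounded, and $\mathbb E[4^n]$ is bounded in $N$ for every disc.

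The limiting moments therefore determine a unique point process, and the eigenvalues converge to it in law. Averaging over the sites gives $\Xi_\theta$.

*Eigenvectors.* By (3.5) with $l=1$, the intensity weighted by $t^{-q}I_q$ is bounded. For the lower bound, enlarge $L$ so that site $1$ is near. Inserting $e^{-y|\xi_1|^2}$ replaces $B_1$ by $B_1+y$. This leaves Lemma 3.2 intact and gains a factor $O(1/y)$. So the expected number of eigenvalues in a disc with $|v_1|^2\le t/y$ is $O(1/y)$. Since $I_q\ge|v_1|^{2q}$, tightness in $(0,\infty)$ follows.

*The limit is not Poisson.* Average (4.6) over the i.i.d. sites, on the event $|a_1|\le\sqrt N$. This event has probability tending to one. On it $|a_1|$ has Gaussian tails, so $(p+|a_1|^2)(\sum s_i^{3/2})^2$ has $L^2$ norm $O(p)$. By (4.7) and the bounded density of sites,
$$\mathbb E\prod_iF_r(a_i)^2\le\exp\big\{N\,\mathbb E\big[2(F_r-1)+(F_r-1)^2\big]\big\}\le\exp\{2(r-p)m_N(p)+Cp\}.$$
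Apply the Cauchy–Schwarz inequality and repeat the preceding argument with $1/t-m_N(p)$ in place of $\vartheta(p)$, using (4.1). The averaged right side of (4.3) is then bounded.

By Fatou's lemma and lower semicontinuity, the left side of (4.3) is finite for $\Xi_\theta$. For a homogeneous Poisson process it is infinite, because $\int_{|z|<1}|z|^{-2}d^2z=\infty$.

*The limit is not Ginibre.* Let $L$ be large. Until the end of this paragraph, constants do not depend on $L$. With probability $e^{-4L^2}$ there is no limiting site in $|a|\le2L$. Given this, $\chi+\log(1+4L^2)$ is centred with variance $O(L^{-2})$. So, with conditional probability at least $\frac12$,
$$|a_1|<3L,\qquad \sum|a_i|^{-3}<C/L,\qquad \chi<-\log L^2 .$$
For $|z|<L$ and large $N$ we then have $|d_i|\ge|a_i|/2\ge L$ and $\big||d_i|^{-2}-s_i\big|\le CL|a_i|^{-3}$. Hence
$$\vartheta':=1/t-\sum|d_i|^{-2}\ge\log L^2-C .$$
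Use (4.4) with $z'=z$ and $p=-L^2/2$:
$$\rho_1(z)\le C\int_0^\infty\exp\Big\{-(r-p)\vartheta'+p^2\sum|d_i|^{-4}\Big\}dr\le e^{-L^2\log L+CL^2}.$$
So $\Xi_\theta$ has no point in $|z|<L$ with probability at least $\frac14e^{-4L^2}$.

The squared moduli of the Ginibre points are distributed as independent Gamma variables of shapes $1,2,\dots$ [11]. The corresponding probability for the Ginibre process is therefore at most $e^{-cL^4}$. This proves Theorem 2.2(ii).

### 4.4 The localized phase

Let $\theta=+\infty$ and keep the conditioning of Section 4.3, so that $\vartheta\sim\theta_N\to\infty$. Let $z$ range over a fixed disc, and relabel the sites so that $a_1$ is nearest to $z$. Only finitely many sites can play this role, and each of them is at distance at least $20\delta$ from all other sites, for some $\delta>0$.

We take either $z'=z$, or $|z-a_1|<\delta$ and $|z'-z|=4\delta$. Let $\mathcal F=\{i\ne1\}$. Then $\sum_{\mathcal F}|d_i|^{-2}$ and $\sum_{\mathcal F}|d_i'|^{-2}$ both equal $\sum s_i+O(1)$.

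Integrate out $x_1$ in (4.2). Let $x_i$, $i\ne1$, be independent exponential variables with means $|d_i|^{-2}$, and put $x_1=1/t-\sum_{i\ne1}x_i$. Then
$$\tilde J=\frac1\pi\,\mathbb E\Big[{\bf 1}_{x_1>0}\,e^{-|d_1|^2x_1}\int_0^\infty dr\,e^{-r/t}\prod_{i\ne1}\Big(1+\frac r{|d_i'|^2}\Big)\,(r+|d_1'|^2)\Big\|\sum_ix_i{\bf w}_i\Big\|^2\Big].$$
Put $\eta=\sum_{i\ne1}x_i/|d_i'|$. We use three facts.

* The variables $|x_1-\vartheta|$ and $\eta$ have a uniformly bounded exponential moment, since $\sum s_i^{3/2}$ is bounded.
* By the triangle inequality, $(r+|d_1'|^2)^{1/2}\|\sum x_i{\bf w}_i\|=x_1+O((1+r)\eta)$.
* The weight $e^{-r/t}\prod_{i\ne1}(1+r/|d_i'|^2)$ lies between $e^{-r(\vartheta+C)-Cr^2}$ and $e^{-r(\vartheta-C)}$.

On the event $\mathcal A=\{|x_1-\vartheta|+\eta\le\sqrt\vartheta\}$, the integral over $r$ is therefore $(1+o(1))\vartheta$. The complement of $\mathcal A$ contributes $O(e^{-c\sqrt\vartheta})$ to $\tilde J$. Uniformly in $z$ and $z'$,
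$$\tilde J=(1+o(1))\,\frac\vartheta\pi\,e^{-(1+o(1))\vartheta|z-a_1|^2}+O(e^{-c\sqrt\vartheta}). \tag{4.8}$$

With $z'=z$, this shows that $\rho_1$ converges to a unit mass at each site. In particular the number $n$ of eigenvalues in $|z-a_1|<\delta$ has $\mathbb En\to1$. With $|z'-z|=4\delta$, Eqs. (4.8) and (4.3) give $\mathbb E[n4^{n-1}]\le1+o(1)$. Hence $\mathbb E[n{\bf 1}_{n\ge2}]\to0$ and $\mathbb P(n=1)\to1$. The eigenvalues thus converge to the limiting sites, which form a Poisson process.

The expected number of eigenpairs outside $\mathcal A$ tends to zero, so $|v_1|^2=tx_1\sim t\theta_N$. On $\mathcal A$ the weight in the expectation is at most $C\vartheta e^{-\vartheta|d_1|^2/2}$, and $\mathbb E\sum_{i\ne1}x_i^q\le C\sum s_i^q\le C$. This gives $\sum_{i\ne1}|v_i|^{2q}=O(t^q)$ in probability and proves Theorem 2.2(iii).

It remains to prove continuity. Let $\theta^{(n)}\to\theta$ with each $\theta^{(n)}$ finite. Choose increasing $N_n$ and $\sigma_{N_n}\ge n$ such that $\theta_{N_n}=\theta^{(n)}$ and the eigenvalue law is within $1/n$ of $\Xi_{\theta^{(n)}}$, in a metric for weak convergence. The convergence already proved, applied along $(N_n)$, gives $\Xi_{\theta^{(n)}}\to\Xi_\theta$. ∎

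### 4.5 Proof of Corollary 2.3

Here $1/t=\mu_{\rm eff}\log N$ and $\theta_N=(\mu_{\rm eff}-1)\log N+O(1)$.

(a) If $\mu_{\rm eff}<1$, then $R_N$ is of the order of a positive power of $N$. So $\mathbb P(\mathcal G_N^c)$ decays faster than any power of $N$. By (4.5) and $I_q\le1$, the event $\mathcal G_N^c$ contributes negligibly to the weighted and the unweighted density. The claim follows from the uniform convergence on $\mathcal G_N$.

(b) Call an eigenpair *good* if it satisfies the stated inequality, and fix one of the two regions $\mu_{\rm eff}<1$, $\mu_{\rm eff}>1$. The expected fraction of eigenpairs which are good and lie in that region is
$$\frac1\pi\int d^2u\;\mathbb E\,\#\{\text{such eigenpairs with }|w/\sigma-u|<N^{-1/2}\}.$$
For $u$ in the region, Theorem 2.2 shows that the integrand has lower limit at least $\pi\nu(u)$. By Fatou's lemma, the fraction has lower limit at least the $\nu$-measure of the region. The two measures are $\max(1-\mu,0)$ and $\min(\mu,1)$. They add up to one, which proves both assertions. ∎

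## 5 Appendices

### Appendix A: Proof of Theorem 1.1

Apply (1.1) to $X$, then to its compression to ${\bf v}_1^\perp$, and so on, $k$ times in all. This produces an $N\times k$ matrix $V=({\bf v}_1,\dots,{\bf v}_k)$ with $V^*V=1$.

Step $j$ constrains only the part of $(X-z_j){\bf v}_j$ orthogonal to ${\bf v}_1,\dots,{\bf v}_{j-1}$. Calling the remaining components $T_{lj}$, we combine the constraints into $\int dT\,\delta(XV-VY)$.

Let the subscript $\perp$ denote compression to the orthogonal complement of the columns of $V$. The Jacobian at step $j$ is $\prod_{l>j}|z_l-z_j|^2\,|\det(X_\perp-z_j)|^2$. Since $GV$ and $G_\perp$ are independent,
$$\rho_k=\frac{|\Delta|^2}{\pi^k}\int dT\,dV\,\delta(V^*V-1)\,\frac{e^{-\|AV-VY\|^2/t}}{(\pi t)^{Nk}}\;\mathbb E\prod_{j=1}^k|\det(A_\perp+\sqrt tG_\perp-z_j)|^2. \tag{A.1}$$
A weight depending on $V$ and $X_\perp$ may be inserted under the integral and the expectation.

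Represent the $k$ determinants by Berezin integrals over vectors $\bar\psi_j,\psi_j$, and their conjugates by integrals over $\bar\varphi_j,\varphi_j$. The average over $G_\perp$ produces
$$e^{-t\sum_{j,l}(\bar\psi_j\varphi_l)(\bar\varphi_l\psi_j)}=\int\frac{dQ}{(\pi t)^{k^2}}\exp\Big\{-\frac{\operatorname{Tr}QQ^*}t+\sum_{j,l}\big(Q_{jl}\bar\psi_j\varphi_l-\bar Q_{jl}\bar\varphi_l\psi_j\big)\Big\}.$$
The Berezin integral is now Gaussian. It equals the determinant of the compression of $\bigoplus_iM_i$ to the orthogonal complement of the range of $1_{2k}\otimes V$.

Write the rows of $V$ as $\sqrt t\,\xi_i^*$. By Jacobi's formula for complementary minors, the expectation in (A.1) is
$$\int\frac{dQ}{(\pi t)^{k^2}}\,e^{-\operatorname{Tr}QQ^*/t}\,\det(t\Sigma)\prod_i\det M_i . \tag{A.2}$$
The product $\det\Sigma\prod\det M_i$ is a polynomial, so singular $M_i$ cause no difficulty.

Finally, $\|AV-VY\|^2/t=\sum_i\xi_i^*(a_i-Y)(a_i-Y)^*\xi_i$, and
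$$\delta(V^*V-1)=\frac{t^{-k^2}}{2^k\pi^{k^2}}\int dS\,\exp\Big\{\frac{\operatorname{Tr}P}t-\sum_i\xi_i^*P\xi_i\Big\}.$$
The Gaussian integral over the $\xi_i$ gives $\langle\det\Sigma\rangle/\prod\det B_i$, and the powers of $t$ cancel. For fixed $T$ and $Q$ the result is $O((1+\|S\|)^{-N})$, which is integrable when $N>k^2$. This justifies the Fourier inversion. The same bound holds with the weights listed in the theorem. ∎
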